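\documentclass[a4paper,USenglish,cleveref,thm-restate]{lipics-v2021}

\usepackage{amsmath,amssymb}
\hideLIPIcs
\nolinenumbers

\title{Stacks Cannot Be Transformed into Queues:\\ Mixed and Separated Layouts with Unbounded Queue Number}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Stacks Cannot Be Transformed into Queues}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Mathematics of computing~Graph theory}
\keywords{queue number, stack number, mixed layouts, separated layouts}

\theoremstyle{plain}
\newtheorem{open}[theorem]{Open Problem}
\crefname{open}{Open Problem}{Open Problems}

\newcommand{\df}[1]{\emph{#1}}
\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\qn}{qn}
\DeclareMathOperator{\mn}{mn}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
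\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\maketitle

\begin{abstract}
A linear layout orders the vertices of a graph and divides its edges into stacks, whose edges do not cross, and queues, whose edges do not nest. Heath, Leighton, and Rosenberg asked in 1992 whether the queue number of a graph is bounded by a function of its stack number. Katheder, Kaufmann, Pupyrev, and Ueckerdt showed that this is equivalent to the same question for mixed layouts, and they proposed a weaker version for separated layouts of bipartite graphs.

We prove that all three questions have a negative answer. There are $n$-vertex graphs of queue number $2^{\Omega(\sqrt{\log n}/\log\log n)}$ with a $3$-stack layout, with a $1$-stack $1$-queue layout, and with a separated $1$-stack $2$-queue layout. None of these numbers of stacks and queues can be lowered. This determines all pairs $(s,q)$ for which $s$-stack $q$-queue graphs have bounded queue number, in both the separated and the non-separated setting.
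\end{abstract}

\section{Introduction}

We study linear layouts of finite simple graphs. Such a layout places the vertices on a line and distributes the edges among pages, each of which can be processed by a stack or by a queue. Our subject is whether a bounded number of stacks can always be replaced by a bounded number of queues. We begin with the definitions.

\subparagraph*{Stack, Queue, and Mixed Numbers.}
Let $\prec$ be a total order of the vertices of a graph $G$. Two edges $(u,v)$ and $(x,y)$ \df{cross} if $u\prec x\prec v\prec y$, and they \df{nest} if $u\prec x\prec y\prec v$. A \df{stack} is a set of edges without a crossing pair, and a \df{queue} is a set of edges without a nesting pair. For $s,q\ge0$, an \df{$s$-stack $q$-queue layout} consists of a vertex order and a partition of the edges into $s$ stacks and $q$ queues, called \df{pages}, which may be empty. A graph with such a layout is an \df{$s$-stack $q$-queue graph}, and we omit a kind of page that is not used. The least number of pages is the \df{stack number} $\sn(G)$ if only stacks are allowed~\cite{BK79}, the \df{queue number} $\qn(G)$ if only queues are allowed~\cite{HR92}, and the \df{mixed number} $\mn(G)$ if both are allowed.

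\subparagraph*{Comparing Stack, Queue, and Mixed Numbers.}
The comparison of stacks and queues goes back to Heath, Leighton, and Rosenberg~\cite{HLR92}. One direction was settled by Dujmovi\'c, Eppstein, Hickingbotham, Morin, and Wood~\cite{DEHMW22}, who found $4$-queue graphs of unbounded stack number. The other direction has remained open.

\begin{open}[Heath, Leighton, and Rosenberg~\cite{HLR92}, see also~\cite{DW05,DEHMW22}]\label{open:stack}
Is there a function $f$ with $\qn(G)\le f(\sn(G))$ for all graphs $G$?
\end{open}

Every $2$-stack graph is planar, and planar graphs have bounded queue number~\cite{DJMMUW20}; the current bound is $33$~\cite{Pup26}. Dujmovi\'c and Wood~\cite{DW05} reduced the whole problem to $3$-stack graphs. Since $\mn(G)\le\sn(G)$, the next problem asks for a formally stronger statement.

\begin{open}[Alam et al.~\cite{ABGKP22}]\label{open:mixed}
Is there a function $f$ with $\qn(G)\le f(\mn(G))$ for all graphs $G$?
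\end{open}

The work closest to ours is by Katheder, Kaufmann, Pupyrev, and Ueckerdt~\cite{KKPU25}. Their main theorem says that \cref{open:stack,open:mixed} are equivalent, and that both reduce to $1$-stack $1$-queue graphs.

\subparagraph*{Separated Linear Layouts.}
A layout of a bipartite graph is \df{separated} if one side of a bipartition comes entirely before the other. In a separated layout, a queue is a weakly increasing relation between the two sides and a stack is a weakly decreasing one. Reversing one side therefore exchanges stacks and queues. For the structure of such layouts under a fixed order, see Haun, Merker, and Pupyrev~\cite{HMP25}.

\begin{open}[Katheder et al.~\cite{KKPU25}]\label{open:sep}
Is there a function $f$ with $\qn(G)\le f(s,q)$ for all graphs $G$ that have a separated $s$-stack $q$-queue layout?
\end{open}

Katheder et al.\ proved that four queues suffice when $s=q=1$. They also reduced \cref{open:sep} to the case $s=1$, $q=6$, and asked about the case $s=1$, $q=2$.

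\subparagraph*{Our Contributions.}
We answer \cref{open:stack,open:mixed,open:sep} in the negative, with the fewest possible pages. In particular, the statements shown to be equivalent in the two main theorems of~\cite{KKPU25} are all false.

\begin{restatable}{theorem}{NonSeparated}\label{thm:nonsep}
There are $n$-vertex bipartite $3$-stack graphs and $n$-vertex bipartite $1$-stack $1$-queue graphs with queue number $2^{\Omega(\sqrt{\log n}/\log\log n)}$. The class of $s$-stack $q$-queue graphs has bounded queue number if and only if $s=0$, or $q=0$ and $s\le2$.
\end{restatable}

Together with~\cite{DEHMW22}, this shows that neither of stack number and queue number is bounded by the other. Moreover, bounded stack number implies bounded sparse twin-width~\cite{BGKTW22}. Hence bounded sparse twin-width does not imply bounded queue number, which answers a question from~\cite{DEHMW22,BGTT22}.

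\begin{restatable}{theorem}{Separated}\label{thm:sep}
There are $n$-vertex graphs with a separated $1$-stack $2$-queue layout and queue number $2^{\Omega(\sqrt{\log n}/\log\log n)}$. The class of graphs with a separated $s$-stack $q$-queue layout has bounded queue number if and only if $s=0$, or $q=0$, or $s=q=1$.
\end{restatable}

Katheder et al.\ also asked whether mixed layouts of bipartite graphs can be made separated using a bounded number of pages. They cannot.

\begin{restatable}{theorem}{NoSeparation}\label{thm:nosep}
For every positive integer $C$, some bipartite $1$-stack $1$-queue graph has no separated $C$-stack $C$-queue layout.
\end{restatable}

The counting argument that gives bounded-degree graphs of large queue number~\cite{Wood08} does not apply here, since there are only $2^{\Oh(n)}$ unlabeled $3$-stack graphs on $n$ vertices. Our obstruction concerns orientation. We take a cyclic group with edges for a few translations and one reflection, and we attach a star to every dyadic interval. The stars force a queue layout to resemble the natural order, in the sense of entropy. To the layout we associate a discrete Hilbert transform, which records on which side of a vertex the nearby intervals are placed. At most scales, this transform is nearly invariant under every translation or reflection whose edges fit into few queues. The translations then make it nearly constant, and the reflection makes the constant nearly zero. An identity of Boole shows that the transform is in fact large.

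Large stars were used to control a vertex order in~\cite{DEHMW22}, through Ramsey arguments. Our choice of a good scale is in the spirit of Tao's entropy decrement argument~\cite{Tao16}, and our routing along a binary tree follows Dujmovi\'c and Wood~\cite{DW05}.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. All constants hidden in $\Oh(\cdot)$ and $\Omega(\cdot)$ are absolute. Expectations are taken over uniformly random choices.

A graph $G$ is an \df{$r$-shallow minor} of $D$ if it arises from a subgraph of $D$ by contracting disjoint connected subgraphs of radius at most $r$. This holds, for example, if $D$ is a subdivision of $G$ with at most $r$ division vertices per edge.

\begin{lemma}[Hickingbotham and Wood~\cite{HW24}, as stated in~\cite{KKPU25}]\label{lm:minor}
If $G$ is an $r$-shallow minor of $D$, then $\qn(G)\le(2r+1)(2\qn(D))^{2r+1}$.
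\end{lemma}

\begin{lemma}[Dujmovi\'c and Wood~\cite{DW05}]\label{lm:subdiv}
For $s\ge3$, every $s$-stack graph has a $3$-stack subdivision and a $1$-stack $1$-queue subdivision in which every edge has an even number of division vertices, and this number is at most $4\lceil\log s\rceil$.
\end{lemma}

The next two facts are classical, and we include their short proofs.

\begin{lemma}[Boole~\cite{Boole57}]\label{lm:boole}
Let $z_1,\dots,z_p$ be distinct reals, let $m_1,\dots,m_p>0$ have sum $m$, and let $h(\xi)=\sum_j m_j/(z_j-\xi)$. For every $\lambda>0$, the set $\{\xi\in\RR:|h(\xi)|>\lambda\}$ has measure $2m/\lambda$.
\end{lemma}

\begin{proof}
The function $h$ increases between its poles and tends to $0$ at infinity. So $\{h>\lambda\}$ is a disjoint union of intervals $(\xi_j,z_j)$, where $\xi_1,\dots,\xi_p$ solve $h(\xi)=\lambda$. These are the roots of $\lambda\prod_j(\xi-z_j)+\sum_jm_j\prod_{i\ne j}(\xi-z_i)$, and Vieta's formula gives $\sum_j(z_j-\xi_j)=m/\lambda$. The set $\{h<-\lambda\}$ is handled symmetrically.
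\end{proof}

\begin{lemma}[see Alon and Roichman~\cite{AR94} and Linial, London, and Rabinovich~\cite{LLR95}]\label{lm:expander}
For $d\ge1$ and $N=2^d$, there is a multiset $A$ of $8d$ elements of $\ZZ_N$ such that every $f\colon\ZZ_N\to\RR$ satisfies
\[
\Ex_x|f(x)-\Ex f|\le2\,\Ex_{a\in A}\Ex_x|f(x+a)-f(x)|.
\]
\end{lemma}

\begin{proof}
Choose the elements of $A$ independently at random. For each $j\in\ZZ_N\setminus\{0\}$, Hoeffding's inequality shows that $\Ex_{a\in A}\cos(2\pi ja/N)>1/2$ has probability at most $e^{-d}$. Fix an $A$ for which this happens for no $j$. Parseval's identity gives
\[
\Ex_{a,x}(f(x+a)-f(x))^2\ge\operatorname{Var}f=\tfrac12\Ex_{x,y}(f(x)-f(y))^2.
\]
For $\{0,1\}$-valued $f$, this says $\Ex_{x,y}|f(x)-f(y)|\le2\,\Ex_{a,x}|f(x+a)-f(x)|$. Integrating over level sets extends this inequality to all $f$. Its left side is at least $\Ex_x|f(x)-\Ex f|$.
\end{proof}

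Finally, we recall some facts on entropy~\cite{CT06}. We view a partition of a finite set $X$ as the random variable that returns the \df{cell} containing a uniformly random $x\in X$. We write $\cE\vee\cF$ for the common refinement of two partitions, $\Ent$ for entropy, and $\Inf$ for mutual information, both in bits. Suppose that $\cF$ and $\cG$ refine $\cE$, and let $Y\in\cE$ and $Z\in\cG$ be the cells containing $x$. Then
\begin{equation}\label{eq:entropy}
\Ex_x\log\frac{|Y|}{|Z|}=\Ent(\cG\mid\cE)
\quad\text{and}\quad
\Ex_x\sum_{F\in\cF}\left|\frac{|F\cap Y|}{|Y|}-\frac{|F\cap Z|}{|Z|}\right|\le\sqrt{2\,\Inf(\cG;\cF\mid\cE)}.
\end{equation}
The second statement follows from the inequalities of Pinsker and Jensen.

\section{Non-Separated Layouts}\label{sec:nonsep}

This section answers \cref{open:stack,open:mixed}. We first construct a graph $G_d$ that has a mixed layout with $\Oh(d)$ pages but needs $2^{\Omega(\sqrt d)}$ queues. Afterwards we reduce the number of pages by subdividing.

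Let $N=2^d$, and identify $X=\ZZ_N$ with $\{0,\dots,N-1\}$. For $0\le t\le d$, let $\cP_t$ be the partition of $X$ into the \df{blocks} $\{i2^t,\dots,(i+1)2^t-1\}$. Let $A$ be given by \cref{lm:expander}. Define the translations $\tau_a(x)=x+a$ and the reflection $\iota(x)=N-1-x$. The vertices of $G_d$ are the elements of $X$ and one \df{center} $c_B$ for every block $B\in\cP_t$ with $1\le t\le d$. There are three types of edges:
\begin{itemize}
\item \emph{translation} edges $(x,\tau_a(x))$ for $x\in X$ and nonzero $a\in A$;
\item \emph{reflection} edges $(x,\iota(x))$ for $x\in X$;
\item \emph{star} edges $(x,c_B)$ for $x\in B$.
\end{itemize}
Repeated edges are kept only once. The graph has fewer than $2N$ vertices and $\Oh(dN)$ edges.

Its \df{natural order} lists $X$ increasingly, followed by the centers of $\cP_1,\dots,\cP_d$, each in the order of their blocks. Every translation splits into two increasing partial maps, and the star edges for each $t$ define a weakly increasing map. Thus there is a family $\Pi$ of at most $17d$ weakly increasing partial maps on $X$ such that the translation and star edges are exactly the pairs $(x,\pi(x))$ with $\pi\in\Pi$. In the natural order, each $\pi\in\Pi$ gives a queue, and the reflection edges form a stack.

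\begin{proposition}\label{prop:core}
There is an absolute constant $R$ such that $\log\qn(G_d)\ge\sqrt d/R^2-3$ for all $d\ge1$.
\end{proposition}

For the proof, fix a $q$-queue layout of $G_d$ with vertex order $\prec$, and let $K=\lceil\log(4q)\rceil$. For $0\le t\le d$, let $\cQ_t$ be the partition of $X$ into sets of $2^t$ elements that are consecutive in the restriction of $\prec$ to $X$. We use only the following two properties of the layout.

\begin{lemma}\label{lm:layout}
\begin{enumerate}[(1)]
\item For $g=\iota$ and for each $g=\tau_a$ with $a\in A$, there is a partition of $X$ into at most $2^{K-1}$ cells such that $g$ preserves $\prec$ on each cell.
\item For $0\le t\le d$, the partition $\cP_t\vee\cQ_t$ has at most $2^{K+d-t}$ cells. Hence $\Ent(\cP_t\mid\cQ_t)=\Ent(\cQ_t\mid\cP_t)\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be a map on $X$ such that $(x,g(x))$ is always an edge. Color $x$ by the queue of this edge and by whether $x\prec g(x)$. This uses at most $2q\le2^{K-1}$ colors. If $x\prec y$ have the same color, then $g(x)\preceq g(y)$, since otherwise their edges nest. This proves~(1), the case of $\tau_0$ being trivial.

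For~(2) we may assume $t\ge1$. Let $g$ map each vertex to the center of its block in $\cP_t$. As we traverse one color class in the order $\prec$, the block of $\cP_t$ and the cell of $\cQ_t$ each change fewer than $2^{d-t}$ times. So the class meets at most $2\cdot2^{d-t}$ cells of $\cP_t\vee\cQ_t$. The entropy bound follows because $\Ent(\cP_t)=\Ent(\cQ_t)=d-t$.
\end{proof}

\subparagraph*{The Transform of a Vertex Order.}
Let $R$ be a sufficiently large integer constant; no constant hidden in $\Oh(\cdot)$ below depends on $R$. Suppose, for a contradiction, that $d\ge R^4K^2$. A \df{scale} is an integer $b$ with $d/2<b\le d$. For a scale $b$, put
\[
L=R^3K,\qquad w=2^{b-L},\qquad u=b-L-R.
\]
Note that $u\ge0$, since $L+R\le2L\le d/2$.

For $x,y\in Y\subseteq X$, let $r_Y(x,y)$ be the rank of $y$ minus the rank of $x$, both taken in $Y$ with respect to $\prec$. For $v>0$, let $\varphi_v(r)=\sgn(r)/(|r|+v)$. With every partition $\cE$ of $X$ we associate the function
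\[
k_\cE(x,y)=
\begin{cases}
\varphi_w(r_Y(x,y))&\text{if $x$ and $y$ lie in the same cell $Y\in\cE$,}\\
0&\text{otherwise.}
\end{cases}
\]
It is \df{antisymmetric}, that is, $k_\cE(y,x)=-k_\cE(x,y)$.

A \df{window} is one of the $N$ sets $\{x,x+1,\dots,x+w-1\}\subseteq\ZZ_N$. For $f\colon X\times X\to\RR$ and $U\subseteq X$, write $f(x,U)=\sum_{y\in U}f(x,y)$, and define
\[
|f|_1=\Ex_x\sum_{y\in X}|f(x,y)|,
\qquad
\|f\|=\frac1w\,\Ex_x\sum_{\text{windows }I}|f(x,I)|.
\]
Both $k_\cE$ and the seminorm $\|\cdot\|$ depend on the scale. Every element lies in $w$ windows, so $\|f\|\le|f|_1$. If $\cE$ refines $\cP_b$, then $|k_\cE|_1\le2\ln(1+2^L)\le2L$. We also have
\begin{equation}\label{eq:blocks}
\|f\|\le\Ex_x\sum_{B\in\cP_u}|f(x,B)|+2^{1-R}|f|_1.
\end{equation}
Indeed, a block of $\cP_u$ is contained in at most $w$ windows. Any other window meeting the block has an end in it, and there are at most $2\cdot2^u=2^{1-R}w$ of those.

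For a translation or reflection $g$, let $f^g(x,y)=f(g(x),g(y))$. Since $g$ permutes the windows, $\|f^g\|=\|f\|$. The first step is that an antisymmetric function must be small if it is nearly invariant.

\begin{lemma}\label{lm:orientation}
Every antisymmetric $f$ satisfies $\|f\|\le2\,\Ex_{a\in A}\|f-f^{\tau_a}\|+\frac12\|f-f^\iota\|$.
\end{lemma}

\begin{proof}
For a window $I$, put $f_I(x)=f(x,x+I)$, so that $\|f\|=\frac1w\sum_I\Ex|f_I|$. We have $(f^{\tau_a})_I(x)=f_I(x+a)$. Moreover, $\iota(x+y)=\iota(x)-y$, so antisymmetry gives
\[
\Ex(f^\iota)_I=\sum_{y\in I}\Ex_xf(x,x-y)=\sum_{y\in I}\Ex_xf(x+y,x)=-\Ex f_I.
\]
By \cref{lm:expander},
\[
\Ex|f_I|\le\Ex|f_I-\Ex f_I|+|\Ex f_I|
\le2\,\Ex_{a\in A}\Ex|f_I-(f^{\tau_a})_I|+\tfrac12\Ex|f_I-(f^\iota)_I|.
\]
It remains to sum over $I$ and divide by $w$.
\end{proof}

The second step is that $k_{\cP_b}$ is not small.

\begin{lemma}\label{lm:large}
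For every scale $b$ we have $\|k_{\cP_b}\|\ge L/10$.
\end{lemma}

\begin{proof}
Write $k=k_{\cP_b}$. For a window $I$, let $p(I)$ be the number of cells of $\cQ_{b-L}$ that meet $I$. Every cell of $\cP_{b-L}\vee\cQ_{b-L}$ meets at most $2w$ windows, so \cref{lm:layout}(2) gives $\sum_Ip(I)\le2^{K+1}N$. Thus at most $N/4$ windows have $p(I)>2^{K+3}$. At most $2^{-L}N\le N/4$ windows are not contained in a block of $\cP_b$. Call the remaining windows \df{good}; there are at least $N/2$ of them.

Let $I$ be good, and let $W\in\cP_b$ contain it. Identify each element of $W$ with its $\prec$-rank in $\{1,\dots,2^b\}$. The partition $\cQ_{b-L}$ splits $I$ into $p\le2^{K+3}$ pieces, and the ranks in a piece differ by at most $w-1$. Let the $j$-th piece have size $m_j$, and pick an element $z_j$ of it. Then $\sum_jm_j=w$. Put
\[
h(\xi)=\sum_j\frac{m_j}{z_j-\xi},
\qquad
S=\{\xi\in(0,2^b]:|z_j-\xi|>w\text{ for all }j\}.
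\]
Let $\xi\in S$, let $x=\lceil\xi\rceil$, and let $y$ lie in the $j$-th piece. The numbers $y-x$ and $z_j-\xi$ differ by at most $w$. So they have the same sign, and $|z_j-\xi|\le|y-x|+w\le|z_j-\xi|+2w$. It follows that
\[
\left|\varphi_w(y-x)-\frac1{z_j-\xi}\right|\le\frac{2w}{(z_j-\xi)^2}.
\]
The right side has integral at most $4$ over $S$. Summing over $y\in I$, we obtain
\begin{equation}\label{eq:compare}
\sum_{x\in W}|k(x,I)|\ge\int_S|h(\xi)|\,d\xi-4w.
\end{equation}

Now let $2^{3-L}\le\lambda\le2^{-K-6}$. By \cref{lm:boole}, the set $\{|h|>\lambda\}$ has measure $2w/\lambda$. We bound its part outside $S$. Let $m_-$ be the sum of the $m_j$ with $z_j\le2^{b-1}$, and let $m_+=w-m_-$. For $\xi<0$ we have
\[
|h(\xi)|\le\frac{m_-}{|\xi|}+\frac{w}{2^{b-1}}\le\frac{m_-}{|\xi|}+\frac\lambda4.
\]
So the part to the left of $0$ has measure at most $4m_-/(3\lambda)$. In the same way, the part to the right of $2^b$ has measure at most $4m_+/(3\lambda)$. The points within distance $w$ of some $z_j$ have measure at most $2pw\le w/(3\lambda)$. Hence $\{\xi\in S:|h(\xi)|>\lambda\}$ has measure at least $w/(3\lambda)$. Integrating over $\lambda$ gives $\int_S|h|\ge\frac{\ln2}{3}(L-K-9)w$. Summing~\eqref{eq:compare} over the good windows yields
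\[
\|k\|\ge\frac{\ln2}{6}(L-K-9)-2.
\]
This is at least $L/10$ for large $R$, because $(\ln2)/6>0.11$ and $L=R^3K$.
\end{proof}

\subparagraph*{Refining the Partition.}
The third step is that, at most scales, $k_{\cP_b}$ hardly changes when we pass to the cells from \cref{lm:layout}(1). We treat two kinds of refinement: cutting cells into intervals, and passing to evenly spread subsets.

\begin{lemma}\label{lm:cut}
Suppose that every cell of $\cG$ consists of $\prec$-consecutive elements of a cell of $\cE$. Then $\|k_\cE-k_\cG\|\le2+2\,\Ent(\cG\mid\cE)$.
\end{lemma}

\begin{proof}
The two functions agree on pairs within a cell of $\cG$. Let $Z\in\cG$ be contained in $Y\in\cE$. For each $r\ge1$, at most $2\min(r,|Z|)$ pairs $(x,y)\in Z\times(Y\setminus Z)$ have $|r_Y(x,y)|=r$. Therefore
\[
\sum_{x\in Z}\sum_{y\in Y\setminus Z}|k_\cE(x,y)|
\le2\sum_{r=1}^{|Y|}\frac{\min(r,|Z|)}{r}
\le2|Z|\Bigl(1+\ln\frac{|Y|}{|Z|}\Bigr).
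\]
Sum over $Z$, divide by $N$, and use~\eqref{eq:entropy} and $\|\cdot\|\le|\cdot|_1$.
\end{proof}

\begin{lemma}\label{lm:thin}
Let $\cE$ refine $\cP_b$, let $\cG$ refine $\cE$, and let $\cF=\cE\vee\cP_u\vee\cQ_u$. Then
\[
\|k_\cE-k_\cG\|=\Oh\Bigl(1+\Ent(\cG\mid\cE)+L\sqrt{\Inf(\cG;\cF\mid\cE)}+2^{-R}L\Bigr).
\]
\end{lemma}

\begin{proof}
Fix cells $Y\in\cE$ and $Z\in\cG$ with $Z\subseteq Y$, and put $\rho=|Z|/|Y|$ and $v=w/\rho$. Let $J_1\prec\dots\prec J_p$ be the nonempty intersections of $Y$ with the cells of $\cQ_u$. The cells of $\cF$ inside $Y$ are the nonempty sets $J_j\cap B$ with $B\in\cP_u$. We consider nonnegative weights $\nu$ on these cells, extended additively to their unions. Call $\nu$ \df{admissible} if $\nu(Y)\le2^b$ and $\nu(J_j)\le v$ for all $j$. For such $\nu$, define
\[
\psi_\nu(i,j)=\frac{\sgn(j-i)}{v+\sum_{\min(i,j)<l<\max(i,j)}\nu(J_l)},
\qquad
T_\nu(i)=\Bigl(\sum_j\psi_\nu(i,j)\,\nu(J_j\cap B)\Bigr)_{B\in\cP_u}.
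\]
We measure the vectors $T_\nu(i)$ in the $\ell_1$-norm $\|\cdot\|_1$. The weights $\mu(F)=|F|$ and $\mu'(F)=|F\cap Z|/\rho$ are both admissible, and both have total $|Y|$. Let
\[
\delta=\frac1{|Y|}\sum_F|\mu(F)-\mu'(F)|,
\]
which is the sum appearing in~\eqref{eq:entropy}.

\emph{Approximating $k_\cE$ and $k_\cG$.} We claim that every $x\in Z\cap J_i$ satisfies
\begin{equation}\label{eq:coarse}
\bigl\|(k_\cE(x,B))_B-T_\mu(i)\bigr\|_1\le13+2\ln(1/\rho),
\qquad
\bigl\|(k_\cG(x,B))_B-T_{\mu'}(i)\bigr\|_1\le13.
\end{equation}
For the first bound, replacing $\varphi_w$ by $\varphi_v$ costs at most $\sum_{r\in\ZZ}|\varphi_w(r)-\varphi_v(r)|\le2\ln(v/w)$. After that, the elements of $J_i$ contribute at most $1$ in total. Let $y\in J_j$ with $j\ne i$, and let $r=r_Y(x,y)$. The number $\beta$ of elements of $Y$ strictly between $J_i$ and $J_j$ satisfies $|r|-2v\le\beta\le|r|$. Hence
\[
|\varphi_v(r)-\psi_\mu(i,j)|\le\frac{2v}{(v+\beta)(v+|r|)}\le\frac{6v}{(v+|r|)^2},
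\]
and these terms sum to at most $12$ over $r\ne0$. For the second bound, note that $T_{\mu'}$ does not change if both $\mu'$ and $v$ are multiplied by $\rho$. So the same calculation applies with $Z$ and $w$ in place of $Y$ and $v$, and no replacement is needed.

\emph{Comparing $T_\mu$ and $T_{\mu'}$.} Let $\nu$ be admissible, and let $m=\sum_{j>i}\nu(J_j)$. Then $\sum_{j>i}\nu(J_j)|\psi_\nu(i,j)|$ is a left Riemann sum for $\int_0^m d\xi/(v+\xi)$ with steps of length at most $v$. It therefore lies between $\ln(1+m/v)$ and $1+\ln(1+m/v)$. The same is true for the sum over $j<i$, with the corresponding $m$. For admissible weights $\nu\le\tilde\nu$, we conclude that
\begin{equation}\label{eq:rows}
\sum_j\nu(J_j)|\psi_\nu(i,j)|\le4L,
\qquad
\sum_j\nu(J_j)|\psi_\nu(i,j)|\le2+\sum_j\tilde\nu(J_j)|\psi_{\tilde\nu}(i,j)|.
\end{equation}

Now let $\nu$ be the cellwise minimum of $\mu$ and $\mu'$. Both $\mu-\nu$ and $\mu'-\nu$ have total $\delta|Y|/2$. Put $\alpha_i=\sum_j(\mu-\nu)(J_j)\,|\psi_\mu(i,j)|$. The numbers $\psi_\nu(i,j)$ and $\psi_\mu(i,j)$ have the same sign, and $|\psi_\nu(i,j)|\ge|\psi_\mu(i,j)|$. So the second part of~\eqref{eq:rows} gives
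\[
\|T_\mu(i)-T_\nu(i)\|_1
\le\alpha_i+\sum_j\nu(J_j)\bigl(|\psi_\nu(i,j)|-|\psi_\mu(i,j)|\bigr)
\le2\alpha_i+2.
\]
Since $|\psi_\mu|$ is symmetric and $\nu\le\mu$, the first part of~\eqref{eq:rows} gives $\sum_i\nu(J_i)\alpha_i\le4L\cdot\delta|Y|/2$. Thus
\[
\sum_i\nu(J_i)\,\|T_\mu(i)-T_\nu(i)\|_1\le(4L\delta+2)|Y|,
\]
and the same holds with $\mu'$ in place of $\mu$. On the remaining weight $\mu'-\nu$, we use the bound $\|T_\mu(i)-T_{\mu'}(i)\|_1\le8L$ from~\eqref{eq:rows}. Altogether,
\[
\sum_i\frac{\mu'(J_i)}{|Y|}\,\|T_\mu(i)-T_{\mu'}(i)\|_1\le12L\delta+4.
\]

As $\mu'(J_i)/|Y|=|Z\cap J_i|/|Z|$, this and~\eqref{eq:coarse} imply
\[
\Ex_{x\in Z}\sum_{B\in\cP_u}|k_\cE(x,B)-k_\cG(x,B)|\le30+2\ln(1/\rho)+12L\delta.
\]
We average over the cell $Z$ of a random element of $X$ and apply~\eqref{eq:entropy}. The lemma then follows from~\eqref{eq:blocks}, since $|k_\cE-k_\cG|_1\le4L$.
\end{proof}

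In the next lemma it is essential that $\cC$ does not depend on the scale. Its $K$ bits of information can then affect only a small fraction of the scales.

\begin{lemma}\label{lm:stable}
Let $\cC$ be a partition of $X$ into at most $2^{K-1}$ cells, let $a\in\ZZ_N$, and put $\cG_b=\cP_b\vee\tau_a(\cP_b)\vee\cC$. For a uniformly random scale $b$,
\[
\Ex_b\|k_{\cP_b}-k_{\cG_b}\|=\Oh(L/\sqrt R).
\]
\end{lemma}

\begin{proof}
Let $M=R^2K=L/R$. Choose $\ell\in\{M+1,\dots,2M\}$ uniformly and independently of $b$, and let $t=b-\ell$. Then $u\le t\le b-R$. Put
\[
\cE=\cP_b\vee\cQ_t,\qquad\cG=\cG_b\vee\cQ_t,\qquad\cF=\cP_u\vee\cQ_u.
\]
Note that $\cF$ refines $\cE$. By \cref{lm:layout}(2),
\[
\Ent(\cQ_t\mid\cG_b)\le\Ent(\cQ_t\mid\cP_b)\le\Ent(\cP_t\mid\cP_b)+\Ent(\cQ_t\mid\cP_t)\le\ell+K\le3M.
\]
So \cref{lm:cut} shows that $\|k_{\cP_b}-k_\cE\|$ and $\|k_{\cG_b}-k_\cG\|$ are both $\Oh(M)$. A block of $\cP_b$ meets at most two cells of $\tau_a(\cP_b)$, so $\Ent(\cG\mid\cE)\le K$. Now \cref{lm:thin} gives
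\begin{equation}\label{eq:reduce}
\|k_{\cP_b}-k_{\cG_b}\|=\Oh\Bigl(L/R+L\sqrt{\Inf(\cG;\cF\mid\cE)}\Bigr).
\end{equation}
By the chain rule,
\[
\Inf(\cG;\cF\mid\cE)\le\Inf(\cC;\cF\mid\cE)+\Ent(\cP_{b-R}\mid\cE)+\Ent(\tau_a(\cP_b)\mid\cP_{b-R}).
\]
We bound the expectations of the three terms, using that there are at least $d/2$ scales.

\begin{itemize}
\item The function $\theta(j)=\Ent(\cC\mid\cP_j\vee\cQ_j)$ is nondecreasing, with values in $[0,K]$. Since $\cE$ refines $\cP_b\vee\cQ_b$, the first term satisfies
\[
\Inf(\cC;\cF\mid\cE)=\Ent(\cC\mid\cE)-\Ent(\cC\mid\cF)\le\theta(b)-\theta(b-L-R).
\]
The sum of the right side over all scales telescopes to at most $(L+R)K\le2LK$. So the expectation is at most $4LK/d\le4/R$.

\item The second term equals $\Ent(\cP_{b-R}\mid\cQ_t)-\Ent(\cP_b\mid\cQ_t)$. Fix $t$. For $t\le j\le d$, the function $j\mapsto\Ent(\cP_j\mid\cQ_t)$ is nonincreasing, with values in $[0,K]$ by \cref{lm:layout}(2). So the sum of the second term over all $b$ with $t+R\le b\le d$ is at most $RK$. There are at most $d$ values of $t$ and at least $dM/2$ pairs $(b,\ell)$. Hence the expectation is at most $2RK/M=2/R$.

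\item The partition $\tau_a(\cP_b)$ splits at most a $2^{-R}$ fraction of the blocks of $\cP_{b-R}$, each into two parts. So the third term is at most $2^{-R}\le1/R$.
\end{itemize}

Thus $\Ex_{b,\ell}\,\Inf(\cG;\cF\mid\cE)\le7/R$. The lemma follows from~\eqref{eq:reduce} and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of \cref{prop:core}]
Let $g$ be $\iota$ or one of the $\tau_a$ with $a\in A$, and let $\cC$ be its partition from \cref{lm:layout}(1). Put $\cG_b=\cP_b\vee g^{-1}(\cP_b)\vee\cC$. The map $g$ sends each cell of $\cG_b$ onto a cell of
\[
g(\cG_b)=\cP_b\vee g(\cP_b)\vee g(\cC),
\]
and it preserves $\prec$ on that cell. Hence $k_{\cG_b}=(k_{g(\cG_b)})^g$, and therefore
\[
\|k_{\cP_b}-(k_{\cP_b})^g\|\le\|k_{\cP_b}-k_{\cG_b}\|+\|k_{g(\cG_b)}-k_{\cP_b}\|.
\]
Since $\iota(\cP_b)=\cP_b$, \cref{lm:stable} applies to both terms on the right, for $\iota$ as well as for the translations. So the left side has expectation $\Oh(L/\sqrt R)$ over the scales. By \cref{lm:large,lm:orientation},
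\[
L/10\le\Ex_b\|k_{\cP_b}\|=\Oh(L/\sqrt R).
\]
This is a contradiction when $R$ is a sufficiently large constant. Thus $d<R^4K^2$, and the proposition follows from $K\le\log q+3$.
\end{proof}

Combining \cref{prop:core} with \cref{lm:minor} gives the form in which we use the lower bound.

\begin{corollary}\label{cor:minor}
If $G_d$ is an $\Oh(\log d)$-shallow minor of $D$, then $\log\qn(D)=\Omega(\sqrt d/\log d)$ as $d\to\infty$.
\end{corollary}

We can now prove our first theorem.

\NonSeparated*

\begin{proof}
Let $G_d'$ be the bipartite graph obtained by subdividing every edge of $G_d$ once. We claim that $\sn(G_d')\le34d+1$. Start with the natural order of $G_d$. For $x<N/2$, insert the division vertex of $(x,\iota(x))$ immediately after $x$. The two halves of all reflection edges then form a single stack. Write each remaining edge in one way as $(x,\pi(x))$ with $\pi\in\Pi$. Append the division vertices of these edges, grouped by $\pi$ and, within each group, in decreasing order of $x$. For a fixed $\pi$, the halves incident to the vertices $x$ form a stack. So do the halves incident to the vertices $\pi(x)$, because $\pi$ is weakly increasing. This proves the claim.

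By \cref{lm:subdiv}, the graph $G_d'$ has a $3$-stack subdivision and a $1$-stack $1$-queue subdivision with an even number of division vertices, $\Oh(\log d)$, on each edge. Both graphs are bipartite, have $\Oh(2^dd\log d)$ vertices, and contain $G_d$ as an $\Oh(\log d)$-shallow minor. For large $n$, take $d=\lfloor(\log n)/2\rfloor$ and add isolated vertices to reach $n$ vertices. The first statement now follows from \cref{cor:minor}.

Consequently, the queue number is unbounded if $s\ge3$, or if $s\ge1$ and $q\ge1$. It is at most $q$ if $s=0$. If $q=0$ and $s\le2$, then the graphs are planar~\cite{BK79}, and their queue number is bounded~\cite{DJMMUW20}.
\end{proof}

\section{Separated Layouts}\label{sec:sep}

We turn to \cref{open:sep}. The aim is to realize all maps in $\Pi$, together with the reflection, by short paths on only three separated pages. We use a binary tree on the integers, written in base $-2$, so that every step reverses the order.

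\begin{lemma}\label{lm:host}
There is a graph $H_d$ with $\Oh(d2^d)$ vertices that has a separated $1$-stack $2$-queue layout and contains $G_d$ as an $\Oh(\log d)$-shallow minor.
\end{lemma}

\begin{proof}
Consider the tree with root $0$ in which the only child of $0$ is $1$, and the children of each other node $v$ are $-2v$ and $-2v+1$. The nodes are distinct integers, since every integer has a unique expression $-2v+i$ with $i\in\{0,1\}$. There are $2^{j-1}$ nodes at depth $j\ge1$. Let $h$ be the least even integer with $2^{h-1}\ge17d$, and assign to each $\pi\in\Pi$ its own node $v_\pi$ of depth $h$.

Let $Y$ be the set of pairs $(v,x)$, where $v$ is a node of depth at most $h+1$ and $x\in X$. Order $Y$ lexicographically, using the usual order of the integers in both coordinates. We define two sets $D_0$ and $D_1$ of arcs on $Y$.
\begin{itemize}
\item For every $v$ of depth at most $h$, the set $D_0$ contains all arcs $(v,x)\to(-2v,\iota(x))$.
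\item For every $v$ of depth less than $h$, the set $D_1$ contains all arcs $(v,x)\to(-2v+1,\iota(x))$.
\item If $\pi\in\Pi$ is part of a translation, then $D_1$ contains $(v_\pi,x)\to(-2v_\pi,\iota(\pi(x)))$ for all $x$ in the domain of $\pi$.
\item If $\pi\in\Pi$ is the map to the centers of $\cP_t$, then $D_1$ contains $(v_\pi,x)\to(-2v_\pi+1,\iota(\lfloor x/2^t\rfloor))$ for all $x\in X$.
\end{itemize}
Each $D_i$ is a weakly decreasing partial map on $Y$. Indeed, the first coordinate of the head depends only on $v$ and strictly decreases with $v$. For fixed $v$, the second coordinate weakly decreases with $x$.

The graph $H_d$ has two vertices $y'$ and $y''$ for each $y\in Y$. It has an edge $(y',y'')$ for each $y\in Y$, and an edge $(y',z'')$ for each arc $y\to z$. List the vertices $y'$ in increasing order of $y$, followed by the vertices $y''$ in decreasing order of $y$. The edges $(y',y'')$ form a stack, and each of $D_0$ and $D_1$ gives a queue. This is a separated $1$-stack $2$-queue layout, and $H_d$ has $2^{h+2}N=\Oh(d2^d)$ vertices.

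Contracting the edges $(y',y'')$ yields the graph on $Y$ whose edges are the arcs. For $x\in X$, let $U_x\subseteq Y$ consist of
\begin{itemize}
\item the pairs $(v,x)$ with $v$ of even depth at most $h$,
\item the pairs $(v,\iota(x))$ with $v$ of odd depth less than $h$, and
\item the pairs $(-2v,\iota(x))$ with $v$ of depth $h$.
\end{itemize}
These sets are disjoint, and $U_x$ is spanned by a tree of height $h+1$ with root $(0,x)$. The arc $(0,x)\to(0,\iota(x))$ in $D_0$ joins $U_x$ to $U_{\iota(x)}$. An arc of the third kind joins $U_x$ to $U_{\pi(x)}$. An arc of the fourth kind joins $U_x$ to a pair that lies in none of these sets. This pair corresponds to $t$ and the block of $\cP_t$ containing $x$, and it serves as the center of that block. Hence $G_d$ is a $(2h+2)$-shallow minor of $H_d$.
\end{proof}

\Separated*

\begin{proof}
For the first statement, take $H_d$ with $d=\lfloor(\log n)/2\rfloor$, add isolated vertices, and apply \cref{cor:minor}. Reversing one side gives a separated $2$-stack $1$-queue layout of the same graph. So the queue number is unbounded whenever $s,q\ge1$ and $s+q\ge3$. It is at most $q$ if $s=0$. It is at most $s$ if $q=0$, by reversing one side. If $s=q=1$, it is at most $4$ by the theorem of Katheder et al.~\cite{KKPU25}.
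\end{proof}

For \cref{thm:nosep}, we show that stacks are of little use in a separated layout of many copies of one graph. Comparing identically laid out copies to orient the vertices is an idea from~\cite{DEHMW22}.

\begin{lemma}\label{lm:copies}
Let $G=(V,E)$ be bipartite. If the disjoint union of $2^{|V|}(s+q)^{|E|}+1$ copies of $G$ has a separated $s$-stack $q$-queue layout, then $\qn(G)\le2(s+q)$.
\end{lemma}

\begin{proof}
By the pigeonhole principle, two of the copies have the same assignment of vertices to sides and of edges to pages. Call $v\in V$ \df{positive} if its first copy precedes its second copy, and \df{negative} otherwise. The two copies of a queue edge cross, so the ends of such an edge have equal signs. The two copies of a stack edge nest, so the ends of such an edge have opposite signs.

We build a separated order of $G$. On each side, list the positive vertices as in the first copy, followed by the negative vertices in the reverse of their order in the first copy. Split every page into two parts according to the sign of the left end of each edge. For a part of a queue, the order is reversed on both sides or on neither. For a part of a stack, it is reversed on exactly one side. In both cases the part is a queue in the new order.
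\end{proof}

\NoSeparation*

\begin{proof}
By \cref{thm:nonsep}, there is a bipartite $1$-stack $1$-queue graph $G$ with $\qn(G)>4C$. Any disjoint union of copies of $G$ is again a bipartite $1$-stack $1$-queue graph, since the layouts can be placed one after another. By \cref{lm:copies}, a union of sufficiently many copies has no separated $C$-stack $C$-queue layout.
\end{proof}

\section{Conclusions and Open Questions}\label{sec:conclusions}

We have shown that queue number is not bounded by stack number, by mixed number, or by separated mixed number. In both settings we have found exactly which numbers of stacks and queues guarantee a bounded queue number. Our results leave the following questions open.

\begin{enumerate}
\item Do $3$-stack graphs of bounded maximum degree have bounded queue number? Our proof needs large stars to obtain \cref{lm:layout}(2). In the opposite direction, the stars of~\cite{DEHMW22} were later avoided by Eppstein et al.~\cite{EHMNSW24}.

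\item How large can the queue number of an $n$-vertex $3$-stack graph be? These graphs have $\Oh(n)$ edges, so their queue number is $\Oh(\sqrt n)$~\cite{DW04}. Our lower bound exceeds every power of $\log n$, but we do not know whether a bound of the form $n^{\Omega(1)}$ holds.
\end{enumerate}

\end{document}
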